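\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Exact dimension of repellors in three-dimensional scattering by hard spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}

The dimension of the invariant set is determined for every system of
non-eclipsing hard spheres in space. When the centres are not coplanar,
the Hausdorff and box-counting dimensions are proved to be both equal to
$2D+1$, where $D$ is the zero of the singular value pressure, and the
trapped part of an incident beam has dimension $D$. No genericity or
pinching hypothesis is needed, and $D$ may lie on either side of one.
At coplanar configurations the dimension is smaller and discontinuous.
The result covers four spheres of any radius $R<\sqrt3/4$ on a regular
tetrahedron of unit edge.

\end{abstract}

\vskip 1.0truecm

PACS numbers: 05.45.Df

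Keywords: chaotic scattering, open billiard, Hausdorff dimension,
Lyapunov dimension.

\newpage

A beam of particles sent against a group of convex obstacles is almost
entirely dispersed after a few collisions. The particles that never
leave start on a fractal set, the future invariant set $I_f$. In the
plane their orbits have one unstable direction, and the dimension is
given by Bowen's equation \cite{mm}. In space there are two unstable
directions, which an oblique collision stretches at different rates. The
initial conditions that share a long sequence of collisions then form a
thin ellipse, and the dimension depends on the relative positions of
these ellipses as well as on their sizes. Formulas in terms of Lyapunov
exponents have been conjectured for typical systems \cite{hoy}, but they
have exceptions, and they do not tell us whether a given scatterer is
typical.

Two dimensions will be used. The {\it Hausdorff dimension} $D_H$ of a
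set is the infimum of the numbers $s$ for which the set has countable
coverings with $\sum_j(\mathrm{diam}\,S_j)^s$ arbitrarily small. The
{\it box-counting dimension} $D_c$ is the limit of $\log N(r)/\log(1/r)$,
if it exists, where $N(r)$ is the number of balls of radius $r$ needed
to cover the set. Since $D_H$ does not exceed the lower limit of this
ratio, an upper bound on $N(r)$ and a matching lower bound on $D_H$
determine both. The purpose of this work is to obtain such bounds for
scattering by hard spheres.

We first bound $N(r)$ by a colouring argument. We then construct
subsystems that carry almost all of the expected dimension, and show
that their orbits are well separated along the weakly unstable
direction. An entropy argument turns this separation into the lower
bound on $D_H$. Coplanar configurations and the relation to earlier work
are discussed at the end.

Consider $m$ disjoint balls in $\mathbb R^3$, of arbitrary radii. We
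assume the {\it no-eclipse condition}: the convex hull of any two balls
meets no other. Let $f$ be the collision map, acting on pairs $z=(q,v)$
of impact point and outgoing unit velocity, and let $\Lambda$ be the set
of points with infinitely many past and future collisions. The following
facts are standard (see \cite{ikawa,wright} and references therein).
Collisions that lie between two other collisions are uniformly
non-tangential. Near $\Lambda$ the map $f$ is analytic and symplectic.
The set $\Lambda$ is hyperbolic, with two-dimensional H\"older bundles
$E^u$ and $E^s$, and it is coded one-to-one by the sequences of spheres
$(s_k)_{k\in\mathbb Z}$ with $s_{k+1}\ne s_k$.

A {\it beam} consists of the particles launched perpendicularly from a
plane $P$ that has all the balls strictly on one side. We call it
{\it regular} if at least one of its particles is trapped and never
touches a sphere tangentially.

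The motivating example is that of Chen {\it et al.} \cite{chen}: four
spheres of radius $R$ centred at the vertices of a regular tetrahedron
of unit edge, with $P$ parallel to the face $123$ and on the side
opposite to sphere $4$. Motter and Letelier \cite{ml} estimated the
dimension of $I_f\cap P$ numerically. They found $0.87\pm0.01$ at
$R=0.37$ and the value one at $R\approx0.41$. Their data suggested that
$D_H=D_c$, and they argued by counting dimensions that the invariant set
has twice this dimension plus one.

This scatterer has no eclipses for $R<\sqrt3/4\approx0.433$, and its
beam is then regular. To see this, minimise the length of a broken line
that starts on $P$ and visits the balls $1,2,1,2,\dots$ a total of $n$
times. The first segment is not obstructed. Since the two balls have
disjoint projections on $P$, the minimiser is an orbit of the beam with
uniformly non-tangential collisions. A limit as $n\to\infty$ is the
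required particle.

For $z\in\Lambda$, let $\alpha_1\ge\alpha_2$ be the singular values of
the inverse of $Df^n|E^u(z)$. Following Falconer \cite{falc}, put
$\varphi^s_n(z)=\alpha_1^s$ for $0\le s\le1$ and
$\varphi^s_n(z)=\alpha_1\alpha_2^{s-1}$ for $1\le s\le2$, and define
\begin{equation}
Z_n(s)=\sum_{w=s_0\dots s_n}\ \sup_{z\in[w]}\varphi_n^s(z),\qquad
\Pi(s)=\lim_{n\to\infty}\frac1n\log Z_n(s),
\label{press}
\end{equation}
where $[w]$ is the set of points whose itinerary starts with $w$. The
pressure $\Pi$ is continuous and strictly decreasing. It is positive at
$0$, and negative at $2$ because $\Lambda$ is not an attractor
\cite{bowen}. Let $D$ be its zero. The subadditive variational principle
\cite{cfh} says that $\Pi(s)$ is the supremum of
$h+\lim n^{-1}\int\log\varphi_n^s\,d\mu$ over the ergodic measures $\mu$,
where $h$ is the entropy. Hence, if $\chi_1\le\chi_2$ are the positive
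Lyapunov exponents,
\begin{equation}
D=\sup_\mu D_L(\mu),\qquad
D_L=\min\left\{\frac h{\chi_1},\ 1+\frac{h-\chi_1}{\chi_2}\right\}.
\label{DL}
\end{equation}

Our result is the following. {\it Suppose that the balls satisfy the
no-eclipse condition and that their centres are not coplanar. Then
\begin{equation}
D_H(\Lambda)=D_c(\Lambda)=2D,\qquad
D_H(I_f\cap P)=D_c(I_f\cap P)=D
\label{main}
\end{equation}
for every regular beam.} The invariant set of the flow is locally the
product of $\Lambda$ with an interval, so both its dimensions equal
$2D+1$. In the proof, logarithms are in base $2$, and $C$, $c>0$ and
$\theta\in(0,1)$ are constants that may change from line to line.

\medskip

We begin with the upper bound. For two points on the same sphere let
$Q(z,z')=(q-q')\cdot(v-v')$. Suppose that both particles go next to the
same sphere, of radius $R$, with flight times $\tau,\tau'$, impact points
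$q_1,q_1'$ and angles of incidence $\psi,\psi'$. The laws of flight and
reflection give
\begin{equation}
Q(fz,fz')=Q(z,z')+\frac{\tau+\tau'}2|v-v'|^2
+\frac{\cos\psi+\cos\psi'}R|q_1-q_1'|^2 .
\label{Q}
\end{equation}
If further collisions follow, the last two terms add up to at least
$c|fz-fz'|^2$. Also $|Q(z,z')|\le|z-z'|^2$. Thus a pair with $Q\ge0$
satisfies
\begin{equation}
|f^jz-f^jz'|\le C\theta^{k-j}|f^kz-f^kz'|,\qquad 1\le j\le k,
\label{grow}
\end{equation}
as long as it follows a common itinerary and further collisions remain.

Let $\Lambda^+$ be the set of points with at least $J$ past collisions
and infinitely many future ones. To each $z\in\Lambda^+$ attach a point
$\bar z\in\Lambda$ with the same itinerary from time $-J$ on. It is
close to $z$ when $J$ is large. Call a pair in $\Lambda^+$ {\it unstable}
if its itineraries agree at times $-J,\dots,0$ and $Q\ge0$ at time $-J$.
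For $J$ large and $|z-z'|$ small, the chord $z'-z$ of an unstable pair
makes an arbitrarily small angle with $E^u(\bar z)$. Indeed, by
(\ref{grow}) any limit of the normalised chords is a tangent vector with
bounded backward iterates.

(A) {\it Let $D<s<2$ and let $J$ be large. For $0<r<1$, the set
$\Lambda^+$ can be split into at most $Cr^{-s}$ classes so that every
unstable pair within one class is at distance at most $r$.}

To prove this, let $\mathcal N(r)$ be the least number of classes. Fix a
large $N$, then a large $J$, and let $r$ be small. The {\it type} of $z$
consists of its word $w=s_0\dots s_N$ and the power of two $\rho$ with
$\rho\le\alpha<2\rho$. Here $\alpha=\alpha_1$ if $s\le1$ and
$\alpha=\alpha_2$ otherwise, computed at $\bar z$ for $N$ collisions.
There are $O(N)$ values of $\rho$, all at most $1/2$. In both cases
$\alpha_1/\rho\le2\rho^{-s}\sup_{[w]}\varphi_N^s$.

Tile $\mathbb R^6$ by cubes of diameter $r$. For a fixed type, join two
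different cubes if they contain the two members of an unstable pair of
that type with $|f^Nz-f^Nz'|\le r/\rho$. Such chords are short, by
(\ref{grow}), and almost tangent to $E^u$. Linearising $f^N$, we see
that the chords starting in a given cube lie within distance $r$ of one
ellipse, with semi-axes $2\alpha_1r/\rho$ and $2\alpha_2r/\rho\le4r$.
So each cube is joined to at most $C\alpha_1/\rho$ others, where $C$ is
an absolute constant. We can therefore colour the cubes with
$C\rho^{-s}\sup_{[w]}\varphi^s_N$ colours so that joined cubes have
different colours.

Classify $z$ by its type, the colour of its cube, and the class of $f^Nz$
at scale $r/\rho$. The image of an unstable pair of one type is unstable,
so an unstable pair with equal data lies in a single cube. Hence
\[
r^s\mathcal N(r)\le CNZ_N(s)\max_\rho\,(r/\rho)^s\mathcal N(r/\rho).
\]
Since $\Pi(s)<0$, we have $CNZ_N(s)<1$ for large $N$, and (A) follows by
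induction on the scale.

Two points of $\Lambda$ on the same sphere either have $Q\ge0$ or, by
(\ref{Q}), have $Q>0$ after time reversal. Classify $z\in\Lambda$ by its
symbols at times $-J,\dots,J$, by the class of $f^Jz$, and by the
corresponding class of the reversed orbit. We obtain at most $Cr^{-2s}$
sets of diameter at most $Cr$. This is the upper bound for $\Lambda$.

Two particles of a beam that first hit the same sphere leave it in states
$z,z'$ with $Q\ge0$. Their distance on $P$ is at most $Cd$, where
$d=|fz-fz'|$, even if the first collision is nearly tangential. In fact,
if $\psi$ is the first angle of incidence, the reflection law gives
$\cos\psi\,|q-q'|\le R|v-v'|\le Cd$. The vector $q-q'$ is a multiple of
$v$ up to an error $Cd$, and the projection of $v$ on $P$ has length at
most $2\cos\psi$. So the projection of $q-q'$ has length at most $Cd$.
Statement (A), applied to $f^Jz$, now covers $I_f\cap P$ by $Cr^{-s}$
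sets of diameter $Cr$.

\medskip

We turn to the lower bound. Choose four non-coplanar centres. Some
dihedral angle of their tetrahedron is not a right angle, because four
normals in space cannot be mutually orthogonal. Number these spheres
$1,2,3,4$ so that this happens at the edge $12$. Write $p$ for the word
$12$, and $O$ for the corresponding fixed point of $f^2$.

Take analytic coordinates $(x,y)\in E^u(O)\times E^s(O)$, identifying the
$x$-plane with the plane perpendicular to the edge $12$. By rotational
symmetry, $Df^2(O)$ is $(x,y)\mapsto(\lambda x,y/\lambda)$ with
$\lambda>1$. Belitskii's theorem \cite{bel} states that a smooth map is
$C^1$ linearisable at a hyperbolic fixed point if no eigenvalue has the
modulus of the product of a stable and an unstable eigenvalue. It applies
here. Matrices and cones in $E^u$ will refer to the $x$-components in
linearising coordinates tangent to the analytic ones. In these components
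each repetition of $p$ near $O$ acts exactly as the scalar $\lambda$.

For a large $L$ we consider pasts $\eta$ that end with $p^L$ and futures
$\xi$ that begin with $p^L$. They define a point $[\eta,\xi]\in\Lambda$
near $O$. An {\it excursion} is an admissible word $w$ whose first and
last symbols are at least $3$. A {\it passage} through $w$ is a piece of
orbit that follows $p^Lwp^L$ between two such points. By the
linearisation, its matrix on $E^u$ is $\lambda^{2L}(g_w+o(1))$ as
$L\to\infty$, where the invertible matrix $g_w$ belongs to the homoclinic
orbit $p^\infty wp^\infty$. Likewise $\lambda^{-n}g_{wp^nw'}\to g_{w'}g_w$.
These matrices are the homoclinic loops of \cite{bv}.

An orbit that uses only the spheres $1,2,3$ lies in the plane of their
centres, by symmetry and uniqueness of the coding. Its unstable wave
front has one principal direction in this plane and one normal to it.
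In a flight, a principal curvature $k$ becomes $k/(1+\tau k)$ and the
corresponding width is multiplied by $1+\tau k$. In a collision the two
curvatures increase by
\begin{equation}
\frac2{R\cos\psi}\quad\mbox{(in the plane)},\qquad
\frac{2\cos\psi}R\quad\mbox{(normal to it)}.
\label{curv}
\end{equation}
These rules are monotone in $k$, and the middle collision of $231$ is
oblique. So $g_3$ is diagonal in the directions $u_+$ (in the plane $123$)
and $u_+^\perp$, and its eigenvalue along $u_+$ has strictly larger
modulus. The same holds for $g_4$, with $u_-$ in the plane $124$. By the
choice of the edge, the four lines $u_\pm,u_\pm^\perp$ are distinct.

Let $\mathcal C$ be a closed double cone of opening $\pi/2$ with $u_\pm$
in its interior. Take $\omega$ small, so that $u_+$ and $u_-$ are at
angle at least $4\omega$ from each other and from $\partial\mathcal C$.
Let $\mathcal C_\pm$ be the closed double cones of opening $\omega^4$
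around $u_\pm$. Choose excursions
\[
e_+=3p^n3\cdots p^n3,\qquad e_-=4p^n4\cdots p^n4,
\]
with $n$ and the number of repetitions large. Their matrices are diagonal
in the same directions as $g_3$ and $g_4$, with as large a ratio of
eigenvalues as we wish. Hence, for large $L$, a passage through $e_\pm$
sends into $\mathcal C_\pm$ every line at angle at least $\omega$ from
$u_\pm^\perp$. In particular it sends $\mathcal C$ into $\mathcal C_\pm$.

Other excursions will carry the entropy. They are obtained as in the
horseshoe approximations of \cite{katok}. Fix an ergodic $\mu$ with
$D_L(\mu)$ close to $D$, and a small $\varepsilon$. The Oseledets--Pesin
reduction theorem \cite{bp} provides bases of $E^u$ along almost every
orbit in which $Df$ has singular values within a factor $2^\varepsilon$
of $2^{\chi_1}$ and $2^{\chi_2}$, and is diagonal in this order if
$\chi_1<\chi_2$. The norms of the changes of basis and of their inverses
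are bounded by a function that varies by at most a factor $2^\varepsilon$
per collision. This function is bounded on some set of measure greater
than $3/4$.

By the Shannon--McMillan--Breiman theorem, for large $n$ at least
$2^{(h-\varepsilon)n}$ words $s_0\dots s_n$ are realised by orbits that
are in this set at times $0$ and $n$. Choose one such orbit for each
word, record its symbols from $-n_0$ to $n+n_0$, and add a symbol $3$ or
$4$ at each end. This gives excursions $w$ of equal length. An orbit
passing through $w$ is within $C\theta^{n_0+\min(k,n-k)}$ of the chosen
one at time $k$. For $n_0$ large, independently of $n$, its matrices in
the same bases are therefore uniformly close to those of the chosen
orbit. For fixed $L$ and large $n$, the matrix $g$ of any passage through
$w$ thus has singular values $2^{(\chi_i+O(\varepsilon))n}$.

The matrix $g$ depends little on the orbit making the passage. Let $o(1)$
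denote a quantity that is small, uniformly in $w$, when $L$ and $n$ are
large. If $\chi_1<\chi_2$, the factors of $g$ contract a fixed cone. The
least expanded direction and the image of the most expanded one are then
determined, up to $C\theta^k$, by the first and the last $k$ factors, so
they vary by $o(1)$. If $\chi_1=\chi_2$, the $k$th factors of two passages
differ by $O(\theta^{L+\min(k,n-k)})$. Moving this error to the nearer end
of the product multiplies it by at most $2^{O(\varepsilon)\min(k,n-k)}$.
The two matrices are therefore related by $g'=(1+o(1))\,g\,(1+o(1))$.

One of the two small cones, say $\mathcal C_i$, is at angle at least
$\omega$ from the least expanded direction of $g$. On this cone $g$
enlarges angles by at most $1/\sin^2\omega$. In both cases, then, the
images of $\mathcal C_i$ under all passages through $w$ lie in one cone
of opening $\omega$. That cone is at angle at least $\omega$ from one of
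the lines $u_\pm^\perp$, say $u_j^\perp$. We define two kinds of
{\it letters}:
\begin{equation}
\begin{array}{ll}
\mbox{ordinary:}&p^L\,e_i\,p^{2L+1}\,w\,p^{2L+1}\,e_j\,p^L,\\[3pt]
\mbox{special:}&p^L\,e\,p^L,\quad
e=e_\pm p^{n_1}e_\pm\cdots p^{n_k}e_\pm,\quad n_1,\dots,n_k\ge2L+2 .
\end{array}
\label{letters}
\end{equation}
There is one ordinary letter for each $w$. In the {\it body} $e$ of a
special letter, the signs and $k\ge0$ are arbitrary. Every letter sends
$\mathcal C$ into $\mathcal C_+$ or $\mathcal C_-$. A sequence of letters
can be read uniquely in either direction from a junction, by counting the
repetitions of $p$ next to each $e_\pm$.

Our alphabet $A$ will consist of the ordinary letters and finitely many
special ones. The sequences in $A^{\mathbb Z}$ code a compact set
$\Omega\subset\Lambda$, on which the shift $F$ is locally a power of $f$.
Let $\nu$ be the Bernoulli measure that gives equal weights to the
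ordinary letters and very small positive weights to the special ones.
An ordinary letter expands the vectors of $\mathcal C$ by
$2^{(\chi_2+O(\varepsilon))n}$ and areas by
$2^{(\chi_1+\chi_2+O(\varepsilon))n}$. Consequently,

(B) {\it the ordinary letters can be chosen so that $D_L(\nu)$ exceeds any
given number less than $D$, whatever the finite set of special letters,
provided their weights are small enough.}

From now on the ordinary letters are fixed, $\tau_0$ is their maximal
length, and $h,\chi_1,\chi_2$ refer to $(F,\nu)$.

\medskip

The choice of the special letters uses analyticity. The graph transform
proof of the stable manifold theorem applies to the holomorphic extension
of $f$. For large $L$ it shows that, in the analytic coordinates, the
local stable manifold of a future $\xi$ is a graph $x=S_\xi(y)$. The maps
$S_\xi$ are holomorphic and uniformly bounded, with small slope, on a
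fixed ball $B\subset\mathbb C^2$. Moreover, for every letter $a$,
\begin{equation}
\sup_B|S_{a\xi}-S_{a\xi'}|\le\tfrac12\sup_{B/2}|S_\xi-S_{\xi'}| .
\label{hol}
\end{equation}
The reason is that the two points above a given $y\in B$ are carried by
the letter to points above $B/2$, while their chord stays in the unstable
cone and is strongly expanded.

For $K>1$, let $\mathcal V_K$ be the family of holomorphic maps
$V:B\to\mathbb C^2$, real at real points, with $\sup_{B/2}|V|=1$ and
$\sup_B|V|\le K$. It is compact by Montel's theorem. At $z=(x,y)\in\Lambda$,
let $\tilde V(z)$ be the projection of the vector $(V(y),0)$ on $E^u(z)$
along $E^s(z)$.

(C) {\it There are a finite set of special letters and $c>0$ with the
following property. For every $V\in\mathcal V_K$ and every future $\xi$,
the set contains a letter $a$ such that, for all pasts $\eta$, the vector
$\tilde V([\eta a,\xi])$ is at distance at least $c$ from the image of
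$\mathcal C$ under $a$.}

Here $\eta$ and $\xi$ range over all pasts ending, and futures beginning,
with $p^L$. We first show that $\tilde V$ cannot vanish at all the points
$[p^\infty ep^L,\xi]$, where $e$ is a body. Let $\sigma(e)\ne0$ be the
linearising $y$-coordinate of $[p^\infty ep^L,p^\infty]$. Each further
repetition of $p$ divides this coordinate by $\lambda$. Hence
\begin{equation}
\lambda^n\left([p^\infty ep^ne_\pm p^L,\xi]-[p^\infty e_\pm p^L,\xi]\right)
\longrightarrow M_{\pm,\xi}\,\sigma(e),
\label{dir}
\end{equation}
where the injective linear map $M_{\pm,\xi}$ is a multiple of the
derivative of the passage through $e_\pm$ along the stable manifold. For
$\xi=p^\infty$ write it as $M_\pm$. Since $f$ is symplectic, $M_\pm$ is
proportional to the inverse transpose of $g_{e_\pm}$. Thus $M_+$ and
$M_-$ have no common invariant line.

Suppose that the vectors $\sigma(e)$ lay on finitely many lines. As
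$\sigma(ep^ne_\pm)\to\sigma(e_\pm)\ne0$, these two vectors would be
parallel for large $n$. By (\ref{dir}), $M_\pm\sigma(e)$ would be parallel
to $\sigma(e_\pm)$ for every $e$. All the $\sigma(e)$ would then lie on
one line, invariant under both $M_+$ and $M_-$, which is impossible.
So, by (\ref{dir}) again, the points $[p^\infty ep^L,\xi]$ accumulate at
$[p^\infty e_+p^L,\xi]$ from infinitely many directions. If $V$ vanished
at all of them, the first nonzero homogeneous term of its Taylor series
would vanish on infinitely many lines, which is also impossible.

Choose, then, a body $e$ with $\tilde V([p^\infty ep^L,\xi])\ne0$, and
pull this vector back through $p^Lep^L$. The result lies outside one of
the two small cones, say $\mathcal C_i$. Put $a=p^Le_ip^nep^L$. As
$n\to\infty$, the point $[\eta a,\xi]$ tends to $[p^\infty ep^L,\xi]$
uniformly in $\eta$, while the part of $a$ that precedes $p^Lep^L$ sends
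$\mathcal C$ into $\mathcal C_i$. For large $n$ this letter has the
required property, with some $c>0$, on a neighbourhood of $(V,\xi)$.
Compactness gives (C).

Let $\Gamma\ge2$ be a Lipschitz constant for $f^{\pm1}$ on $\Lambda$, and
take $K=\Gamma^{12\tau_0}$. Note that $K$ does not depend on the special
letters. The construction is symmetric under time reversal: the
symplectic form identifies $DF^{-1}|E^s$ with the transpose of $DF|E^u$,
the cone $\mathcal C$ is self-dual, and the matrices $g_{e_\pm}$ are
symmetric. We include in $A$ the special letters given by (C) for both
directions of time. Their weights are taken so small that (B) holds and
the mean length of a letter is at most $2\tau_0$. In what follows, pasts,
futures and words $w,v$ are made of letters of $A$, and constants may
depend on $A$ and $\nu$.

\medskip

We next introduce a coordinate along the weakly unstable direction. The
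strictly invariant cone gives a H\"older dominated splitting
$E^u=E^w\oplus E^{uu}$ over $\Omega$, with $E^{uu}\subset DF(\mathcal C)$.
In particular $\chi_1<\chi_2$. Let $\ell_z$ be the linear form that
vanishes on $E^s\oplus E^{uu}$ and equals one on a H\"older unit vector
field in $E^w$. Define $b_n$ by
$\ell_z=b_n(z)\,\ell_{F^nz}\circ DF^n$. By domination, the inverse of
$DF^n|E^u$ has norm at most $C|b_n|$.

Suppose that $z'$ and $z''$ follow $z\in\Omega$ for $n$ letters and that
their chords $\delta_j=F^jz''-F^jz'$, taken in the analytic coordinates,
lie in the unstable cone. The numbers
$\epsilon_j=|F^jz'-F^jz|+|F^jz''-F^jz|$ have a bounded sum, and
$\delta_j=DF(F^jz)^{-1}\delta_{j+1}+O(\epsilon_j|\delta_{j+1}|)$. Project
this relation on $E^u$ and use the discrete Gronwall inequality. For
$0\le i\le j\le n$ we get
\begin{equation}
\begin{gathered}
|b_i|\,|\delta_i|\le C|b_n|\,|\delta_n|,\qquad
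|\delta_n|\le C\|DF^n(z)\|\,|\delta_0|,\\
|b_i\ell_{F^iz}(\delta_i)-b_j\ell_{F^jz}(\delta_j)|
\le C|b_n|\,|\delta_n|\,(\epsilon_i+\dots+\epsilon_j),
\end{gathered}
\label{chord}
\end{equation}
where $b_i=b_i(z)$. Hence, for $z,z'\in\Omega$ with the same past, the
following limit exists uniformly:
\begin{equation}
T(z,z')=\lim_{k\to\infty}
\frac{\ell_{F^{-k}z}(F^{-k}z'-F^{-k}z)}{b_k(F^{-k}z)}
=\ell_z(z'-z)+O(|z'-z|^2).
\label{T}
\end{equation}
If the first letters of the futures agree, then
$T(z,z')=b_1(z)T(Fz,Fz')$. Also, because
$\ell_{F^{-k}z}-\ell_{F^{-k}z'}\to0$,
\[
T(z,z'')-T(z,z')=\kappa(z,z')\,T(z',z''),\qquad
\kappa(z,z')=\lim_{k\to\infty}\frac{b_k(F^{-k}z')}{b_k(F^{-k}z)} .
\]
The function $\kappa$ is H\"older, and $|\kappa|$ is bounded away from
zero and infinity.

Fix a future $o$ and put $Y_\eta(\xi)=T([\eta,o],[\eta,\xi])$. This is a
continuous function, and the last two identities give the exactly affine
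relation
\begin{equation}
Y_\eta(w\xi)=Y_\eta(wo)+\beta_\eta(w)\,Y_{\eta w}(\xi),\qquad
\beta_\eta(a_1\dots a_n)=\prod_{j=1}^n\beta(\eta a_1\dots a_j).
\label{aff}
\end{equation}
Here $\beta(\eta a)=\kappa([\eta,o],[\eta,ao])\,b_1([\eta,ao])$ is a
nonvanishing H\"older function of the past. The product telescopes to
$\kappa([\eta,o],[\eta,wo])\,b_n([\eta,wo])$. So $|\beta_\eta(w)|$ is
comparable to $|b_n([\eta,w\xi])|$ for every $\xi$, and
$\int\log|\beta|\,d\nu=-\chi_1$.

(D) {\it If $\xi$ and $\xi'$ have different first letters, then for all
$r>0$}
\begin{equation}
\nu\{\eta:\ |Y_\eta(\xi)-Y_\eta(\xi')|\le r\}\le Cr^c .
\label{trans}
\end{equation}

To prove this, put $z=[\eta,\xi]$ and $z'=[\eta,\xi']$, so that
$|z-z'|\ge c$. Let $v_k$ be the word formed by the last $k$ letters of
$\eta$, and $\tau(v_k)$ its number of collisions. Define
\[
G_k=S_{v_k\xi'}-S_{v_k\xi},\qquad M_k=\sup_B|G_k|,\qquad
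m_k=\sup_{B/2}|G_k| .
\]
The points $F^{-k}z$ and $F^{-k}z'$ are the intersections of these two
stable graphs with one unstable manifold. Their distance is thus at most
$Cm_k$, which gives $m_k\ge c\,\Gamma^{-\tau(v_k)}$. Expanding the graphs
to first order, we also find
\begin{equation}
F^{-k}z'-F^{-k}z=\tilde G_k(F^{-k}z)+O(M_k^2).
\label{G}
\end{equation}

Except with probability $C\theta^n$, we have $\tau(v_n)\le3\tau_0n$. Since
$M_{k+1}\le m_k/2$ by (\ref{hol}), we then have
\[
\prod_{k<n}\frac{M_k}{m_k}\le\frac{M_0}{M_n}\le CK^{n/4}.
\]
Each factor is at least one. So, for any fixed $k_0$ and large $n$, at
least $n/2$ of the times $k\in[k_0,n)$ satisfy $G_k/m_k\in\mathcal V_K$.

Reveal the letters of $\eta$ backwards, one at a time. The word $v_k$
determines whether $k$ is such a time, and also which letter (C) assigns
to $(G_k/m_k,\,v_k\xi)$. The next letter revealed is this one with
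probability at least the smallest weight. Apart from a further probability
$\theta^n$, this happens for some $k$. By (C), (\ref{T}) and (\ref{G}),
\[
|T(F^{-k}z,F^{-k}z')|\ge cm_k-CM_k^2\ge cm_k/2
\]
if $k_0$ is large, because $M_k^2\le K2^{-k}M_0m_k$. As $|b_k|\le C$, we
get $|T(z,z')|\ge c\,\Gamma^{-3\tau_0n}$ outside a set of pasts of measure
$C\theta^n$. This proves (D).

For two different words $w,w'\in A^n$ and any future $\zeta$, we can
remove the common prefix by (\ref{aff}) and apply (\ref{trans}). This
costs a factor $C^n$ in the probability. Summing over the pairs of words,
we find $M>\chi_1+1$ such that
\begin{equation}
\min_{w\ne w'\in A^n}|Y_\eta(w\zeta)-Y_\eta(w'\zeta)|>2^{-Mn}
\label{sep}
\end{equation}
with probability tending to one, for random $\eta$ and $\zeta$.

\medskip

The separation (\ref{sep}) determines the dimension of the distribution
of $Y_\eta$. We follow the strategy of Hochman \cite{hoch} and of
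B\'ar\'any, Hochman and Rapaport \cite{bhr}. The proof is given in full,
since the coefficients in (\ref{aff}) depend on the whole past.

(E) {\it As $t\to\infty$, in probability with respect to $(\eta,\xi)$,}
\begin{equation}
-\frac1t\log\nu\{\zeta:\ |Y_\eta(\zeta)-Y_\eta(\xi)|\le2^{-t}\}
\longrightarrow\min\{1,h/\chi_1\}.
\label{info}
\end{equation}

In this proof we group the letters in blocks, so that $|\beta|<1$. For a
random variable $X$ let $H_k(X)$ be the entropy of $\lfloor2^kX\rfloor$.
Regard $Y_\eta$ as a function of the random future, and put
$\gamma_t(\eta)=H_t(Y_\eta)/t$ for integer $t$.

For $k>0$ let $w_k$ be the shortest prefix of $\xi$ with
$|\beta_\eta(w_k)|\le2^{-k}$. The law of the past $\eta w_k$ is at most
$C\nu$. Indeed, appending $n$ random letters preserves $\nu$, and for any
given past only boundedly many $n$ make the product of the last $n$
factors $|\beta|$ comparable to $2^{-k}$. Conditioning on $w_k$ and using
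(\ref{aff}) gives
\begin{equation}
H_{k+t}(Y_\eta)-H_k(Y_\eta)\ge t\,\mathbb E_\xi\,\gamma_t(\eta w_k)-C .
\label{win}
\end{equation}

By concavity of entropy, $\gamma=\liminf\gamma_t$ satisfies
$\gamma(\eta)\ge\sum_a\nu(a)\gamma(\eta a)$. Stationarity and ergodicity
make it constant almost everywhere. Average (\ref{win}) over real
$k\in(0,n)$ and let $n\to\infty$. The ergodic theorem gives
\[
\gamma\ge\int\gamma_t\,\frac{\log(1/|\beta|)}{\chi_1}\,d\nu-\frac Ct .
\]
The weight here is a probability density bounded away from zero, and
$(\gamma-\gamma_t)_+\to0$ boundedly. Hence $\gamma_t\to\gamma$ in $L^1$.
We assume that $\gamma<1$ and show that $\gamma\ge h/\chi_1$.

We need Hochman's inverse theorem (\cite{hoch}, Theorems 2.7 and 4.11),
in the following averaged form. Given $\varepsilon'>0$ and an integer $j$,
there is $\delta>0$ such that the following holds for large $t$. If $X$
and $Z$ are independent, with values in a fixed bounded interval, and
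$H_t(X+Z)<H_t(X)+\delta t$, then all but $\varepsilon't$ of the integers
$1\le i\le t$ satisfy
\[
H_{i+j}(X)-H_i(X)>(1-\varepsilon')j\quad\mbox{or}\quad
H_{i+j}(Z)-H_i(Z)<\varepsilon'j .
\]

Fix a small $\varepsilon$, and take $X=Y_\eta$ and
$\varepsilon'=\min\{\varepsilon/4,(1-\gamma)/2\}$. If some $Z$ with
$H_t(Z)\ge\varepsilon t$ satisfies the hypothesis, the first alternative
holds for at least $\varepsilon t/3$ integers. Then
\[
\gamma_t(\eta)\ge\gamma+\frac{(1-\gamma)\varepsilon}6
-\frac1t\sum_{i\le t}
\left(\gamma-\frac{H_{i+j}(Y_\eta)-H_i(Y_\eta)}j\right)_+-O(j/t).
\]
By (\ref{win}), the expectation of the term with the sum tends to zero as
$j\to\infty$, uniformly in $t$. Fix $j$ large. Since $\gamma_t\to\gamma$,
Markov's inequality shows that for large $t$ such a $Z$ exists only for a
set of pasts of measure less than $\varepsilon$. We always have
$H_t(X+Z)\ge H_t(X)-C$ and $H_t(Z)\le t+C$. So, outside this exceptional
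set, every independent $Z$ in the fixed interval satisfies
\begin{equation}
H_t(Y_\eta+Z)\ge H_t(Y_\eta)+\delta\,(H_t(Z)-\varepsilon t)-C .
\label{gain}
\end{equation}
On the exceptional set the same holds with a further loss of $\delta t$.

Now write $\xi=w\zeta$, with $w\in A^n$ and $n$ much larger than $t$, and
put $Y=Y_\eta(\xi)$. Let $U$ record the last $l$ letters of $w$, the sign
of $\beta_\eta(w)$, and $\lfloor2^l\log|\beta_\eta(w)|\rfloor$, where $l$
is large in terms of $t$. It takes $O(n)$ values. Let $w^*$ be an
independent copy of $w$ given $(\eta,U)$, also independent of $\zeta$.

Take $k\ge(\chi_1+\varepsilon)n$. Then $|\beta_\eta(w^*)|>2^{-k}$ with
probability tending to one. On this event split $\zeta=v\zeta'$, where $v$
is the shortest prefix with $|\beta_\eta(w^*v)|\le2^{-k}$. The past
$\eta'=\eta w^*v$ has law at most $C\nu$ there. Since $w$ and $w^*$ have
the same $U$, the H\"older continuity of $\beta$ and the uniform continuity
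of $Y$ give, for $l$ large,
\begin{equation}
Y=Z+\beta_\eta(w^*v)\,Y_{\eta'}(\zeta')+O(2^{-k-t}),\qquad Z=Y_\eta(wvo).
\label{conv}
\end{equation}

Given $\eta,U,w^*,v$ and $\lfloor2^kZ\rfloor$, the two terms of
(\ref{conv}) are independent and each ranges over an interval of length
$O(2^{-k})$. We may thus rescale and apply (\ref{gain}). If $\zeta'$ is
given as well, the law of $Z$ is unchanged, and $Y$ is a translate of $Z$
up to $O(2^{-k-t})$. Write $\Delta_k=H_{k+t}-H_k$. This is a conditional
entropy, so further conditioning does not increase it. Averaging, we obtain
\[
\Delta_k(Y\,|\,\eta)\ge
t\,[\gamma-C\delta\varepsilon-o_t(1)-o_n(1)]
+\delta\,\Delta_k(Y\,|\,\eta,U,\zeta),
\]
where $o_t(1)\to0$ as $t\to\infty$, and $o_n(1)\to0$ as $n\to\infty$ for
fixed $t$.

Sum this in steps of $t$, from $k=\lceil(\chi_1+\varepsilon)n\rceil$ until
the level $Mn$ is passed. The left side adds up to $\gamma$ times the
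length of this range, up to $o(n)$. At the lower end,
$H_k(Y|\eta,U,\zeta)\le\gamma k+o(n)$. At the upper end this entropy is
at least $hn-o(n)$, by (\ref{sep}). Dividing by $n$ and letting
$n\to\infty$, we find
\[
\delta\,[h-\gamma(\chi_1+\varepsilon)]\le M\,[C\delta\varepsilon+o_t(1)].
\]
Let $t\to\infty$, divide by $\delta$, and let $\varepsilon\to0$. The
result is $h\le\gamma\chi_1$.

In all cases, then, $\gamma\ge\min\{1,h/\chi_1\}$. The left side of
(\ref{info}) is bounded, and its mean is $\int\gamma_t\,d\nu+O(1/t)$. In
probability it is at most $1+o(1)$, since there are $O(2^t)$ intervals of
length $2^{-t}$ to be occupied. It is also at most $h/\chi_1+o(1)$, since
the set in (\ref{info}) contains the cylinder of $w_{t+C}$. It follows that
$\gamma=\min\{1,h/\chi_1\}$ and that (E) holds.

\medskip

It remains to pass from $Y$ to phase space. Let $W$ be a disc, given as a
graph of small slope over the $x$-plane, within distance $\epsilon_*$ of
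the local unstable manifold of $\eta$. Let $X(\xi)$ be its intersection
with the stable manifold of $\xi$.

(F) {\it Let $s<D_L(\nu)$. For almost every $\eta$ and all small
$\epsilon_*$, there is a set $E$ of futures of positive measure such that
$\nu\{\xi'\in E:|X(\xi')-X(\xi)|\le r\}\le Cr^s$ for all $\xi\in E$ and
$r>0$. In particular, $D_H(X(E))\ge s$.}

For $w\in A^n$, apply (\ref{chord}) to $X(w\zeta)$ and $X(w\zeta')$, with
$z=[\eta,w\zeta]$, between the times $0$ and $n-k$. Here
$\epsilon_j\le C(\epsilon_*\theta^j+\theta^{n-j})$. At time $n-k$ the
chord differs by $O(\theta^{n-k})$ from the corresponding chord on the
unstable manifold. Taking first $k$ and then $n$ large, and using
(\ref{T}), we get
\begin{equation}
|Y_{\eta w}(\zeta)-Y_{\eta w}(\zeta')|\le
C\,\frac{|X(w\zeta)-X(w\zeta')|}{|\beta_\eta(w)|}+C\epsilon_*+o(1)
\label{disc}
\end{equation}
uniformly as $n\to\infty$.

Fix a small $\varepsilon$. After a past $\eta'$, call a block $v\in A^N$
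{\it short} if $|\beta_{\eta'}(v)|\le2^{-(\chi_1-\varepsilon)N}$. Call it
{\it good} if it is short and the short blocks $v'$ with
\begin{equation}
|Y_{\eta'}(vo)-Y_{\eta'}(v'o)|\le2^{-(\chi_1-2\varepsilon)N}
\label{good}
\end{equation}
have total probability at most $2^{-(\gamma\chi_1-4\varepsilon)N}$. By (E),
with $t\approx(\chi_1-3\varepsilon)N$, a block is good with probability
greater than $1-\varepsilon$ if $N>1/\varepsilon$ is large. By the ergodic
theorem and Egorov's theorem, for almost every $\eta$ there is a set $E$
of positive measure on which the frequency of good blocks converges
uniformly, as do the averages that define $h$, $\chi_1$ and $\chi_2$.

Let $n$ be a large multiple of $N$, let $r=2^{-(\chi_2+\varepsilon)n}$,
and let $n'$ be the largest multiple of $N$ not exceeding $n\chi_2/\chi_1$.
Fix $\xi\in E$ and consider the $\xi'\in E$ with $|X(\xi')-X(\xi)|\le r$.
Stable manifolds with different first letters are a fixed distance apart.
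By the second inequality of (\ref{chord}), all these $\xi'$ therefore
share their first $n$ letters, an event of probability $2^{-hn+o(n)}$.

Suppose that two of them share a prefix $w$, whose length is a multiple
of $N$ in $[n,n')$, and continue with good blocks $v$ and $v'$. Since
$r\le|\beta_\eta(wv)|$, (\ref{disc}) and (\ref{aff}) imply (\ref{good})
for $\eta'=\eta w$, provided $\epsilon_*$ is small in terms of $N$. So,
given $w$, the possible good continuations have total probability at most
$2^{-(\gamma\chi_1-4\varepsilon)N}$. A fraction at least $1-2\varepsilon$
of the blocks between $n$ and $n'$ is good, and their positions can be
chosen in at most $2^{(n'-n)/N}$ ways. Conditioning block by block, we
bound the measure of all these $\xi'$ by
\[
2^{-[h+\gamma(\chi_2-\chi_1)-O(\varepsilon)]n}.
\]
For $\gamma=\min\{1,h/\chi_1\}$ we have
$[h+\gamma(\chi_2-\chi_1)]/\chi_2=D_L(\nu)$. This proves (F).

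In a regular beam, a neighbourhood of the non-tangential trapped particle
is carried by its collisions onto a smooth disc. This disc is transverse
to the stable manifold of the particle, because its tangent vectors have
$Q>0$ and grow by (\ref{grow}). By the inclination lemma, a piece of it
that goes on to follow a long final segment of $\eta$ is mapped
diffeomorphically onto a disc $W$ as above. Thus (F) and (B) give
$D_H(I_f\cap P)\ge D$.

For $\Lambda$ we use the following theorem \cite{ly,bps}. For a compactly
supported ergodic hyperbolic measure of a $C^2$ diffeomorphism, the
conditional measures on the stable and unstable manifolds have local
dimensions that are constant almost everywhere, and the local dimension
of the measure is their sum. Only the map near the support is involved,
so the theorem applies to $(F,\nu)$. Taking for $W$ the unstable manifold
itself, (F) shows that the unstable dimension is at least $D_L(\nu)$. The
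alphabet was chosen so that the same proof applies to $F^{-1}$, which has
the same entropy and exponents. Hence $D_H(\Lambda)\ge2D_L(\nu)$, and (B)
completes the proof of (\ref{main}).

\medskip

The hypothesis on the centres cannot be removed. If they are coplanar,
$\Lambda$ is the invariant set of a planar billiard. Its dimension is
$2D_0$, where $D_0$ is the maximum of $h/\chi_2$ and $\chi_2$ is the
exponent in the plane \cite{mm}. The maximising measure has full support,
so (\ref{curv}) gives $\chi_1<\chi_2$ for it, and (\ref{DL}) gives
$D\ge D_L>D_0$. Thus {\it the formula $D_H(\Lambda)=2D$ holds if and only
if the centres are not coplanar.}

For $m\ge4$ the dimension actually jumps at every coplanar configuration.
In such a configuration both exponents are integrals of continuous
functions. Concatenate long typical words of the maximising measure,
separated by short words that contain $123$. This gives an ergodic measure
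$\mu'$ with $D_L(\mu')>D_0$, whose orbits have oblique collisions at
bounded intervals. By (\ref{curv}), $E^u$ has a dominated splitting over
its support, so its exponents vary continuously when the centres move.
By (\ref{main}), all nearby non-coplanar configurations have dimension at
least $2D_L(\mu')-o(1)$, which stays above $2D_0$. Discontinuities of this
kind were known for other hyperbolic sets \cite{bdv}.

The result also justifies the Hausdorff sums of \cite{ml} when $D<1$, the
regime for which they were designed. These are
$K_n(s)=\sum_j(\mathrm{diam}\,c_{n,j})^s$, where the $c_{n,j}\subset P$
are the sets with prescribed first $n$ collisions. Let $D<s\le1$. The
linearisation used for (A) applies to any two particles of $c_{n,j}$,
except during a bounded number of initial and final collisions. Going
back over a block $w$ of $N$ collisions multiplies their distance by at
most $3\sup_{[w]}\alpha_1$. So $K_n(s)\le C(3Z_N(s))^{n/N}\to0$ for large
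$N$. For $s<D$ we have $K_n(s)\to\infty$, since these sets cover
$I_f\cap P$ and their diameters tend to zero.

We close with a comparison with earlier rigorous work. For open billiards
in space, Wright \cite{wright}, extending the planar estimates of Kenny
\cite{kenny}, bounded $D_H(\Lambda)$ above and below in terms of extreme
curvatures, angles and distances. His two bounds differ, and they lose a
further factor unless a pinching condition makes the stable and unstable
holonomies Lipschitz. He noted that the product conjecture of Hasselblatt
and Schmeling \cite{hs} would remove this factor. For spheres, (\ref{main})
gives the exact value without pinching. For expanding maps, the upper
bound by the zero of the pressure is known \cite{falc,fs}, and the
covering of ellipses behind (A) goes back to Douady and Oesterl\'e
\cite{do}.

Equality was proved for planar self-affine sets in \cite{bhr}, and Ren and
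Shen \cite{rs} combined that method with analyticity to treat
Weierstrass-type graphs. The closest result is due to Li, Pan, Tong and Xu
\cite{lptx}, who build on a projection theorem of Wu \cite{wu}. They obtain
equality for expanding repellors of surface maps that are either generic,
or dominated and non-integrable. A system of spheres is not generic, and
$E^u$ has no dominated splitting over $\Lambda$, because the orbits of
period two are conformal. Moreover, reducing it to a smooth expanding
surface map would require smooth holonomies. Statements (A), (D) and (F)
are what allow us to dispense with such a reduction.

To summarise, the Hausdorff and box-counting dimensions of the repellor
of non-eclipsing, non-coplanar spheres coincide and are given by the zero
of (\ref{press}). For the tetrahedron this proves the equality $D_H=D_c$
and the value $2D+1$ proposed in \cite{ml}, for all $R<\sqrt3/4$. This
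range contains the radii for which $D\le1$ was found there. The eclipsing
range $\sqrt3/4\le R<1/2$ and the monotonicity of $D$ in $R$ are not
settled by the present argument.

\end{document}
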